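\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{expl}{Example}

\title{Crux, toughness and Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chv\'atal conjectured in 1973 that every graph of sufficiently large constant toughness is Hamiltonian. We prove this up to a power of $\log\log n$: every $n$-vertex graph of toughness at least $(\log\log n)^{O(1)}$ has a Hamilton cycle. In fact $n$ can be replaced by the independence number. The best general bound in the literature is of order $\sqrt n$, and toughness $\omega(\log^3 n)$ was recently shown to give an almost spanning cycle.

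The proof uses an analogue of the crux of a graph, with the ratio of order to independence number in place of average degree. We show that minimal subgraphs on which this ratio is large behave like cliques in the construction of Hamilton cycles.
\end{abstract}

\section{Introduction}
A basic problem in graph theory is to decide how well connected a sparse graph must be in order to contain a long cycle. Haslegrave, Hu, Kim, Liu, Luan and Wang~\cite{crux} proved that every graph has a cycle of length linear in its \emph{crux}, the order of a smallest subgraph that keeps a fixed proportion of the average degree. Their cycle lies in a single sublinear expander. A Hamilton cycle must cover every such dense patch exactly, and must also travel between the patches.

\subsection{Motivations}
The classical condition tying the patches together is toughness. A graph $G$ is \emph{$t$-tough} if, whenever $G-S$ has $p\ge2$ components, we have $|S|\ge tp$. Hamiltonian graphs are $1$-tough, and Chv\'atal~\cite{Chv} proposed an approximate converse.

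\begin{conj}\label{conj}
There is a constant $t_0$ such that every $t_0$-tough graph on at least three vertices is Hamiltonian.
\end{conj}

Bauer, Broersma and Veldman~\cite{BBV} showed that $t_0\ge9/4$ is necessary. The conjecture is known for special classes, such as chordal graphs~\cite{CJKL,KK} and dense almost regular graphs~\cite{Shan}. For general $n$-vertex graphs, the least toughness known to force a Hamilton cycle has long been $(1+o(1))\sqrt{n/2}$; see~\cite{CHS}.

There has been recent progress on long cycles. Segal and Verstra\"ete~\cite{SV} found cycles of length $\Omega(n^{1/20})$ in $15$-tough graphs, and Ma and Zhao~\cite{MZ} obtained linear length under a condition lying between toughness and expansion. Closest to our work, Christoph, Hunter and Sudakov~\cite{CHS} proved that toughness $\omega(\log^3n)$ gives a cycle of length $(1-o(1))n$. They use the fact that random induced subgraphs inherit toughness. This approach meets a barrier at $\log n$.

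\begin{expl}\label{ex:power}
The $t$-th power of a long $n$-cycle is $t$-tough. If $t=o(\log n)$, then the subgraph induced by a random half of its vertices is disconnected with high probability.
\end{expl}

\subsection{Toughness and Hamilton cycles}
Our main result gives a Hamilton cycle far below this barrier. We write $\alpha(G)$ for the independence number of $G$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ on at least three vertices which is $t$-tough for some
\[t\ge C\big(\log\log(\alpha(G)+16)\big)^{432}\]
is Hamiltonian. In particular, toughness $(\log\log n)^{433}$ suffices for all large $n$.
\end{theorem}

We have not optimised the exponent. Theorem~\ref{thm:main} does not settle Conjecture~\ref{conj}, but it shows that a non-Hamiltonian $t$-tough graph must have independence number doubly exponential in a power of $t$. For comparison, the Chv\'atal--Erd\H os theorem~\cite{CE} gives a Hamilton cycle when $t\ge\alpha(G)/2$.

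The proof packs into $G$ minimal subgraphs $W$ for which $|W|/\alpha(W)$ is large. We call these \emph{pieces}; they play the role of the crux. Unlike $G$ itself, a piece keeps its expansion under suitable random colourings. Our central result, Theorem~\ref{thm:piece}, says that any system of paths on the uncoloured vertices of a piece can be completed to a cycle through all the coloured vertices. Here is the idea. The piece contains a hub which can close up a very sparse set of path ends. To make the ends sparse, we repeatedly choose \emph{one} end of each path and move it by rotations along an auxiliary path, always in the same direction. No cycle can arise in this way. Each chosen end is either joined to another one or acquires a huge set of possible positions, so $(\log\log |W|)^{O(1)}$ rounds suffice. Finally we connect the pieces by paths covering the rest of $G$.

Several ingredients come from earlier work. The choice of pieces follows the idea behind sublinear expanders~\cite{KS} and the crux~\cite{crux}, and rotations go back to P\'osa~\cite{Posa}. One step of Lemma~\ref{lem:colour} adapts the sprinkling argument of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}. The hub serves the same purpose as the linking structures used for expanders in~\cite{HMMP,DMMPS,BJ}. Hall's theorem for hypergraphs was applied to toughness by Kabela and Kaiser~\cite{KK}, and to linking in sublinear expanders by Buci\'c and Montgomery~\cite{BM}.

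\subsection{Random subgraphs of a tough graph}
Let $V_p$ contain each vertex of $G$ independently with probability $p$. By \cite[Theorem~1.2]{CHS}, if $G$ is $t$-tough and $p^2t=\omega(\log n)$, then $G[V_p]$ is $\Omega(p^2t)$-tough with high probability. Theorem~\ref{thm:main} therefore gives the following.

\begin{cor}
If $G$ is a non-complete $t$-tough graph on $n$ vertices and $p^2t=\omega(\log n)$, then $G[V_p]$ is Hamiltonian with high probability.
\end{cor}

For $p=1/2$, Example~\ref{ex:power} shows that $\log n$ is the correct order.

\medskip
\noindent\textbf{Organisation.} Section~\ref{sec:prelim} collects the tools that we cite. Section~\ref{sec:pieces} establishes the expansion of pieces, and Section~\ref{sec:inside} constructs cycles inside them. In Section~\ref{sec:join} we join the pieces and prove Theorem~\ref{thm:main}. Section~\ref{sec:conc} has some closing comments.

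\section{Preliminaries}\label{sec:prelim}
Logarithms are natural unless a base is shown. For a vertex set $X$, we write $N(X)$ for its external neighbourhood, $\Gamma(X)$ for the set of all vertices with a neighbour in $X$, and $\alpha(X)$ for the independence number of the subgraph it induces. Neighbours assigned to a family of vertices are \emph{private} if no vertex is assigned twice; we find such assignments by Hall's theorem. A \emph{linear forest} is a union of disjoint paths. Each path has two \emph{ends}, so an isolated vertex counts as two ends.

A sum of independent indicators with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$. In a graph of maximum degree $\Delta$, each vertex lies in at most $(e\Delta)^x$ connected sets of size $x$. We use both facts without further comment.

\subsection{Toughness}
In a non-complete $t$-tough graph, the minimum degree is at least $2t$ and every independent set $I$ satisfies $|N(I)|\ge t|I|$. We also need the following.

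\begin{theorem}[\cite{EJKS}]\label{thm:factor}
For even $d$, every $d$-tough graph on more than $d$ vertices has a $d$-regular spanning subgraph.
\end{theorem}

\subsection{Matroid bases and connectors}
\begin{lemma}[\cite{AB,AH}]\label{lem:basis}
Consider a matroid on $E$ with rank function $r$, in which each element has a non-empty set of at most $\rho$ \emph{resources}. Suppose that for every $F\subseteq E$ there are $\rho(r(E)-r(F))$ elements outside $F$ with pairwise disjoint resource sets. Then some basis has pairwise disjoint resource sets.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the complex of sets of elements with pairwise disjoint resource sets, and let $\eta$ denote topological connectivity plus two. The Aharoni--Haxell bound~\cite{AH} states that $\eta(\mathcal C[S])\ge\nu/\rho$ if $\mathcal C[S]$ has a face of size $\nu$. Hence $\eta(\mathcal C[S])\ge r(E)-r(E\setminus S)$ for all $S\subseteq E$. By the theorem of Aharoni and Berger~\cite[Theorem~4.5]{AB}, this condition implies that $\mathcal C$ contains a basis.
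\end{proof}

For a vertex set $T$, a \emph{$T$-connector} is a family of edge-disjoint paths with ends in $T$ such that replacing each path by an edge gives a connected multigraph on $T$.

\begin{theorem}[West and Wu~\cite{WW}]\label{thm:WW}
If every edge cut separating two vertices of $T$ has at least $10j$ edges, then there are $j$ edge-disjoint $T$-connectors.
\end{theorem}

\subsection{The local lemma}
Suppose we have independent random variables indexed by vertices $v$, and numbers $\eta_v\in(0,1)$. An event $A$ \emph{uses} a specified non-empty set of vertices whose variables determine it. Its \emph{weight} is $w(A)=\mathbb P[A]\exp(\sum\eta_v)$, where the sum is over the vertices it uses.

\begin{lemma}\label{lem:LLL}
Suppose that, in a finite family of events, those using any vertex $v$ have total weight at most $\eta_v/2$. Then with positive probability none of the events occurs.
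\end{lemma}
\begin{proof}
All weights are at most $1/2$, so $1-w(B)\ge e^{-2w(B)}$. Thus $\mathbb P[A]\le w(A)\prod_B(1-w(B))$, where $B$ ranges over the events sharing a vertex with $A$. This is the hypothesis of the Lov\'asz local lemma.
\end{proof}

\section{Pieces}\label{sec:pieces}
Fix an integer $b$ exceeding a large absolute constant, and put
\[\psi(x)=b^6\big(\log\log(x+16)\big)^{402}.\]

\begin{defn}
A non-empty vertex set $X$ is \emph{heavy} if $|X|\ge\psi(|X|)\alpha(X)$. A \emph{piece} is the subgraph induced by an inclusion-minimal heavy set.
\end{defn}

In this section and the next we work inside one piece $W$, of order $N\ge b^6$. Set
\[\lambda=\lceil\log\log N\rceil,\qquad L_a=2^{\lambda^a},\qquad k=\lambda^{120}.\]
As $N$ is large, $L_2\ge\log^{100}N$, $L_{a+1}\ge L_a^{100}$ and $L_{57}\le N^{1/100}$. A set $X\subseteq V(W)$ is \emph{fragmented} if every component of $W[X]$ has at most $L_{57}$ vertices.

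\subsection{Expansion}
\begin{lemma}\label{lem:expand}
Every fragmented set $X$ has $|N(X)|\ge\lambda^{401}|X|$. Every set $X$ with $|X|\le N/2$ has $|N(X)|\ge|X|/\log^2N$.
\end{lemma}
\begin{proof}
Let $X\ne\varnothing$ and $Z=V(W)\setminus(X\cup N(X))$. Minimality gives $\alpha(Z)\ge|Z|/\psi(N)$, while $\alpha(X)+\alpha(Z)\le\alpha(W)\le N/\psi(N)$. Hence
\[|X|+|N(X)|\ge\psi(N)\alpha(X).\]
Again by minimality, $\alpha(X)\ge|X|/\psi(L_{57})$ if $X$ is fragmented, and $\alpha(X)\ge|X|/\psi(N/2)$ if $|X|\le N/2$. It remains to note that $\psi(N)/\psi(L_{57})=\Omega((\lambda/\log\lambda)^{402})$ and $\psi(N)/\psi(N/2)=1+\Omega(1/(\lambda\log N))$.
\end{proof}

The degrees in $W$ may be very large. To use the local lemma, we witness the expansion of small sets in subgraphs of small degree.

\begin{lemma}\label{lem:H}
There are spanning subgraphs $H_2\subseteq\dots\subseteq H_{27}$ of $W$ such that $\Delta(H_a)\le L_a^5$, and $|N_{H_a}(X)|\ge\lambda^{200}|X|$ whenever $|X|\le L_a^3$.
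\end{lemma}
\begin{proof}
Fix $a$, write $K=\lambda^{200}$, and call a set \emph{small} if its size is at most $L_a^3$. Let $H$ be an edge-maximal spanning subgraph with $\Delta(H)\le L_a^4$. Let $U$ be the set of vertices of $H$-degree below $L_a^4$, so that $H[U]=W[U]$. Take a maximal family of disjoint non-empty sets $U_j\subseteq U$ such that each small $X\subseteq U_j$ has $|N(X)\cap U_j|\ge4K|X|$. Put $Y=U\setminus\bigcup U_j$.

By maximality, any $Y'\subseteq Y$ can be exhausted by repeatedly removing a non-empty small set $X$ together with its fewer than $4K|X|$ remaining neighbours. These sets $X$ form a fragmented set of size at least $|Y'|/(4K+1)$. So $|\Gamma(Y')|\ge4K|Y'|$ by Lemma~\ref{lem:expand}. Give each vertex of $Y$ a set of $4K$ private neighbours, and add these edges to $H$.

Let $X$ be small. If $X\not\subseteq U$, then $|N_H(X)|\ge L_a^4-L_a^3\ge K|X|$. Otherwise at least half of $X$ lies in $Y$ or in $\bigcup U_j$, and $|N_H(X)|\ge2K|X|-|X|$. Also $\Delta(H)\le2L_a^4$. Let $H_a$ be the union of the graphs obtained for $2,\dots,a$.
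\end{proof}

\subsection{Good colourings}
We colour some of the vertices of $W$ with $k$ colours. A \emph{class} is the set of vertices of one colour.

\begin{defn}
Such a colouring is \emph{good} if the following hold for all distinct classes $Z,Z'$.
\begin{itemize}
\item[(G0)] At least $N/4$ vertices are uncoloured, and $|Z|\ge N/(4k)$.
\item[(G1)] $|N_{H_a}(X)\cap Z|\ge\lambda^{75}|X|$ whenever $2\le a\le27$ and $|X|\le L_a^3$.
\item[(G2)] $|N(X)\cap Z|\ge\lambda^{70}|X|$ whenever $X$ is fragmented.
\item[(G3)] With $A=Z\cup Z'$, we have $|N(X)\cap A|\ge|X|/L_3$ whenever $X\subseteq A$ and $|X|\le|A|/2$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:colour}
Independently leave each vertex of $W$ uncoloured with probability $1/2$, and otherwise give it a uniformly random colour. Put $\eta_v=1/L_3$. There is a family of events such that those using any one vertex have total weight at most $1/(4L_3)$, and the colouring is good if none of them occurs.
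\end{lemma}
\begin{proof}
First take the events that (G0) fails. They use all $N$ vertices and have total weight at most $(k+1)\exp(N/L_3-N/(16k))\le1/N$.

\medskip\noindent\textbf{Property (G1).} Let $X$ be a set of size $x\le L_a^3$ which is connected in the square $H_a^2$. Fix $\lambda^{200}x$ vertices of $N_{H_a}(X)$. For each colour, take the event that fewer than $\lambda^{75}x$ of them receive it. Its weight is at most $\exp(x-\lambda^{80}x/16)$. For given $x$, each vertex is used by at most $\exp(\lambda^{28}x)$ such events. So their total weight at a vertex is at most $\exp(-\lambda^{79})$. For an arbitrary set $X$, the components of $H_a^2[X]$ have $H_a$-neighbourhoods which are disjoint from each other and from $X$. This gives (G1).

\medskip\noindent\textbf{Property (G2).} From now on write $H=H_2$ and $\Delta=L_2^5$. Consider the non-empty fragmented sets $X$ for which all components of $H^2[X]$ have more than $L_2$ vertices. At most $2^xN^{x/L_2}(e\Delta^2)^x\le\exp(\lambda^3x)$ of them have size $x$. For each of them fix $\lambda^{200}x$ vertices of $N_W(X)$, and take events as above. Their total weight is at most $\exp(-\lambda^{79})$.

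Given any fragmented set $X$, apply (G1) to the components of $H^2[X]$ of size at most $L_2$, and the new events to the union of the others. We obtain $|N(X)\cap Z|\ge\lambda^{75}|X|/2-|X|$, which gives (G2).

\medskip\noindent\textbf{Property (G3).} Fix two colours, with classes $Z,Z'$, and an ordering of $V(W)$. Let $\varphi(v)=v$ for $v\in Z$. For other $v$, let $\varphi(v)$ be the first $H$-neighbour of $v$ in $Z$, if there is one. For vertex sets $T,B$, let $X$ be the union of the components of $H[Z\setminus B]$ that meet $T$, and put $S=\varphi^{-1}(X)$ and $x=|X|$. The \emph{outcome} of $(T,B)$ records $X$, and which vertices within $H$-distance two of $X\cup T$ belong to $Z$. It determines $S$, and whether a given outcome occurs depends only on these vertices.

Consider any $T,B$ and any possible outcome with
\begin{equation}\label{eq:outcome}
x\ge1,\qquad|T|+|B|\le2x/L_2,\qquad|S|\le N/2.
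\end{equation}
If a set $D$ covers all edges leaving $S$, then $N(S\setminus D)\subseteq D$. So $|D|\ge x/(2\log^2N)$ by Lemma~\ref{lem:expand}. By K\H onig's theorem we can fix a matching of $\lceil x/(2\log^2N)\rceil$ edges leaving $S$. Take the event that this outcome occurs and fewer than $x/\log^3N$ edges of the matching lie inside $A=Z\cup Z'$.

Given the outcome, vertices lie in $A$ independently, each with probability at least $1/(2k)$. So the event has conditional probability at most $\exp(-2x/\log^3N)$. It uses at most $L_2^{11}x$ vertices. For fixed $(T,B)$ the outcomes are mutually exclusive. Also $T\neq\varnothing$, so $x\ge L_2/2$. The total weight of all these events is therefore at most
\[k^2\sum_{x\ge L_2/2}(N+1)^{4x/L_2}\exp\Big(\frac{L_2^{11}x}{L_3}-\frac{2x}{\log^3N}\Big)\le\frac1N.\]
The claimed bound on the weights follows.

Suppose that none of our events occurs but (G3) fails. By (G1), $\varphi$ is defined everywhere. There is a partition $A=X_1\cup B\cup X_2$, with no edges between the non-empty sets $X_1,X_2$, such that $|B|\le2|X_i|/L_3$ for $i=1,2$. We may assume that $X=X_1\cap Z$ satisfies $|\varphi^{-1}(X)|\le N/2$. As $\varphi(X_1)\subseteq X\cup B$, we have $|X_1|\le(\Delta+1)(x+|B|)$. Hence $x\ge|X_1|/(2\Delta)$ and $|B|\le4\Delta x/L_3$.

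The set $X$ is a union of components of $H[Z\setminus B]$. At most $\Delta|B|$ of them have an $H$-neighbour in $B$. The others are components of $H[Z]$, so have more than $L_2$ vertices by (G1). Taking one vertex from each component gives a set $T$ satisfying \eqref{eq:outcome}. Thus at least $x/\log^3N$ disjoint edges $uv$ have $u\in A\cap S$ and $v\in A\setminus S$. If $u,v\notin B$, then $u\in X_1$, so $v\in X_1$, and so $\varphi(v)\in B$. All these edges therefore meet $B\cup\varphi^{-1}(B)$. This set has size at most $(\Delta+2)|B|<x/\log^3N$, a contradiction.
\end{proof}

\section{Cycles inside a piece}\label{sec:inside}
\begin{theorem}\label{thm:piece}
Let $W$ be a piece with a good colouring. Let $F$ be a linear forest on some of the uncoloured vertices, whose edges need not belong to $W$. Then $W\cup F$ has a cycle which contains $F$ and whose other vertices are exactly the coloured vertices.
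\end{theorem}

Put $m=\lambda^{56}$. Each construction below takes its own classes. In total we need $O(m^2)$ classes, which is fewer than $k$.

\subsection{Fans and linking}
Let $Z_1,\dots,Z_d$ be distinct classes, and let $\sigma\colon\bigcup Z_i\to V(W)$ be injective on each $Z_i$. A \emph{route} of length $i$ from a vertex $x$ is a sequence $w_1,\dots,w_i$ with $w_j\in Z_j$, where $w_1$ is adjacent to $x$ and $w_{j+1}$ is adjacent to $\sigma(w_j)$. Its \emph{tip} is $\sigma(w_i)$, or $x$ if $i=0$.

A \emph{fan} of depth $i$ with root $x$ consists of $2^i$ routes of length $i$ from $x$, forming a complete binary tree whose nodes on each level are distinct vertices. Routes or fans are \emph{disjoint} if they share no vertex $w_j$; they may share roots. Disjoint fans of the same positive depth have distinct tips. Giving each tip two private neighbours in $Z_{i+1}$ extends disjoint fans of depth $i$ to depth $i+1$. A fan is \emph{plain} if $\sigma$ is the identity.

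\begin{lemma}\label{lem:link}
Let $a\in\{5,12\}$ and $d=\lambda^a$, and let $Z_1,\dots,Z_d,Z'$ be distinct classes. Suppose that we are given pairs $x_i\ne y_i$ outside these classes and, for each pair, plain fans of depth $d$ at $x_i$ and at $y_i$, with all fans disjoint. Then there are internally disjoint $x_i$--$y_i$ paths, each consisting of a route in each of its two fans and a \emph{middle} path on at most $L_4$ vertices of $Z_d\cup Z'$.

Moreover, let $B(v)\ni v$ be sets of size at most $L_{a-1}$ such that $u\in B(v)$ if and only if $v\in B(u)$. Then we can ensure that no $B(v)$ meets two middle paths.
\end{lemma}
\begin{proof}
Put $A=Z_d\cup Z'$ and $\varepsilon=1/L_3$, and work in $W[A]$. We first show that each $S\subseteq A$ lies in a set $S'$ of size at most $10L_3|S|$ such that any two vertices outside $S'$ are joined by a path on at most $L_4$ vertices avoiding $S$.

We may assume $|S|<\varepsilon|A|/10$. Take a maximal $D\subseteq A\setminus S$ with $|D|\le|A|/2$ and $|N(D)\setminus S|\le\varepsilon|D|/2$. By (G3), $|D|\le2|S|/\varepsilon<|A|/5$. Let $S'=S\cup D$. By maximality, every $X\subseteq A\setminus S'$ with $|X|\le|A|/4$ has at least $\varepsilon|X|/2$ neighbours outside $S'$. By (G3), every $X$ with $|A|/4<|X|\le|A|/2$ has at least $\varepsilon|X|/2$ neighbours outside $S$. So from any vertex outside $S'$ we reach more than half of $A$ in $O(L_3\log N)$ steps avoiding $S$, as required.

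Now consider all candidate middle paths, labelled by their index $i$, with the partition matroid allowing one path for each index. The resources of a path are the vertices of $\bigcup B(u)$, taken over its vertices $u$; if no sets are specified, use $B(u)=\{u\}$. Put $\rho=L_4L_{a-1}$. By Lemma~\ref{lem:basis} it suffices to find, for each non-empty index set $I$, a family of $\rho|I|$ candidates with labels in $I$ and disjoint resource sets.

Suppose that a maximal such family is smaller. Let $S$ consist of those $u\in A$ for which $B(u)$ contains one of its resources. Then $|S'|\le10L_3\rho^2L_{a-1}|I|<L_a|I|$. Each fan has $L_a$ tips, so for some $i\in I$ both fans have a tip outside $S'$. Joining these tips extends the family, a contradiction.
\end{proof}

\subsection{Ordered paths}
\begin{lemma}\label{lem:ordered}
Given distinct classes $Z_0,\dots,Z_m$, there is a path which visits all vertices of $Z_0$, then all vertices of $Z_1$, and so on, and whose other vertices lie in $\lambda^5+1$ further prescribed classes.
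\end{lemma}
\begin{proof}
Start with each vertex of $Z_j$ as a path of \emph{type} $j$. We grow disjoint plain fans through the further classes, one at each end of each path, starting from depth $0$.

At the current depth, suppose that ends of two different paths of the same type have adjacent tips. Join these paths through the two routes and the edge between the tips, and discard the two fans. Repeat while possible. The remaining tips of any one type then form a fragmented set, since each component lies among the at most $2L_5$ tips belonging to one path. By (G2), every set $S$ of tips has at least $\lambda^{70}|S|/(m+1)\ge4|S|$ vertices of the next class in $\Gamma(S)$. A vertex is a tip at most twice, so all remaining fans can be extended.

At depth $\lambda^5$, list the paths in order of type and join consecutive ones by Lemma~\ref{lem:link}.
\end{proof}

Fix $m+1$ such paths $P_1,\dots,P_{m+1}$, using disjoint collections of classes, and direct each from its first class to its last. A \emph{route along $P_j$} uses the classes $Z_1,Z_2,\dots$ of $P_j$, with $\sigma(w)$ the predecessor of $w$ on $P_j$.

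Let $B_a(v)$ be the ball of radius $10\lambda^a$ about $v$ in $H_a\cup P_1\cup\dots\cup P_{m+1}$. Then $|B_a(v)|\le L_{2a+1}$. A set is \emph{$a$-sparse} if it has at most $L_a$ vertices in every $B_a(v)$.

\begin{lemma}\label{lem:sparse}
Let $2\le a\le27$ and let $X$ be $a$-sparse. Take any $\lambda^a$ classes, and suppose that $\sigma(w)$ is always $w$ or a neighbour of $w$ on some $P_j$. Then there are disjoint fans of depth $\lambda^a$, twenty at each vertex of $X$, whose adjacencies are all edges of $H_a$.
\end{lemma}
\begin{proof}
Suppose that we have such fans of depth $i<\lambda^a$, and measure distances as in the definition of $B_a(v)$. Each tip is within distance $2\lambda^a$ of its root. So a ball of radius $8\lambda^a$ contains at most $20L_a^2\le L_a^3$ tips.

Let $S$ be a set of tips and $v\in S$. For some $j\le3\lambda^a$, the ball of radius $2j+2$ about $v$ contains at most twice as many vertices of $S$ as the ball of radius $2j$. Keep the vertices in the smaller ball as a cluster, remove those in the larger ball from $S$, and repeat. The clusters contain at least half of the original set. They have size at most $L_a^3$ and are pairwise at distance at least three. By (G1), at least $\lambda^{75}|S|/2\ge40|S|$ vertices of the next class have an $H_a$-neighbour in $S$. So the fans can be extended.
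\end{proof}

\subsection{The hub}
\begin{lemma}\label{lem:hub}
Let $Q$ be a set with $2\le|Q|\le3N/L_{26}$ and at most $2\log N$ vertices in each $B_{12}(v)$. Given $\lambda^{13}$ classes disjoint from $Q$, there is a subgraph $K\subseteq W$, consisting of $Q$ and vertices from these classes, with the following property. For every set $M$ of disjoint pairs from $Q$, regarded as additional edges, $K\cup M$ has a Hamilton cycle containing $M$.
\end{lemma}
\begin{proof}
\textbf{Step 1: an abstract hub.} Write $Q=\{q_1,\dots,q_s\}$. Form blocks $\{q_i,q_i',c_i,c_i',e_i,e_i'\}$ for $1\le i\le s$. The \emph{rigid} edges are $q_iq_i'$, $c_ic_i'$ and $e_ie_{i+1}'$, with indices modulo $s$. They form a perfect matching. Put an \emph{optional} edge between any two vertices in the same block or in consecutive blocks. Each vertex meets at most $17$ optional edges. We claim that
\begin{itemize}
\item[($*$)] every $M$ extends by optional edges to a perfect matching whose union with the rigid edges is a single cycle.
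\end{itemize}
Indeed, $M$ and the rigid edges form disjoint paths. For $i=1,\dots,s-1$ in turn, move $c_i'$ to the next block if block $i$ contains an odd number of ends. Regard the paths as edges between the modified blocks. This multigraph is connected and has even degrees. An Euler tour tells us how to join the ends by optional edges.

Property ($*$) survives a double subdivision of an optional edge, if we adjust the rigid edges. Replace an optional edge $uv$ by an optional path $uxyv$, and replace the rigid edge $uu'$ at $u$ by rigid edges $uy$ and $xu'$. If a cycle did not use $uv$, replace $uu'$ by $uyxu'$. If it did, replace $u'uv$ by $u'xuyv$. By induction, whenever the optional edges are replaced by paths of odd length, there is a perfect matching of rigid edges for which ($*$) holds.

\medskip\noindent\textbf{Step 2: the optional edges.} Every set $S$ with $|S|>4\alpha(W)$ contains an odd cycle of length at most $2\log_2N+1$. Otherwise all balls of radius at most $\log_2N$ in subgraphs of $W[S]$ are bipartite. We could then repeatedly choose such a ball which is at least as large as its neighbourhood, keep its larger side, and delete the ball and its neighbourhood. This would give $\alpha(S)\ge|S|/4$.

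From one class, choose $5s$ single vertices and, for each of the at most $51s$ optional edges, one such odd cycle, so that no $B_{12}(v)$ meets two of these objects. This can be done greedily. The choices exclude at most $56sL_2L_{25}^2\le N/(8k)$ vertices. By (G0) at least $N/(8k)$ vertices remain, whereas $\alpha(W)\le N/\lambda^{401}$ by Lemma~\ref{lem:expand}. The single vertices will represent the abstract vertices outside $Q$. Each $B_{12}(v)$ contains at most $L_2$ vertices from $Q$ and these objects.

For each optional edge $uv$, fix an edge $xy$ of its odd cycle and form the pairs $(u,x)$ and $(y,v)$. Link all these pairs by Lemmas~\ref{lem:sparse} and~\ref{lem:link}, with $a=12$ and $B(\cdot)=B_5(\cdot)$. One of the two $x$--$y$ arcs of the cycle makes the resulting $u$--$v$ path odd. So we have embedded the optional edges as internally disjoint odd paths.

\medskip\noindent\textbf{Step 3: the rigid edges.} A ball $B_5(v)$ meets at most one middle path, and any fan meeting it has its root in $B_{12}(v)$. It therefore contains at most $L_2+L_4+20L_2\lambda^{12}\le L_5$ vertices of the embedded graph. So the vertex set of this graph is $5$-sparse. Take the rigid edges given by Step~1, and realise them as disjoint paths through new classes, using Lemmas~\ref{lem:sparse} and~\ref{lem:link} with $a=5$. By ($*$), the resulting graph $K$ is as required.
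\end{proof}

\subsection{Proof of Theorem~\ref{thm:piece}}
\textbf{Step 1: placing the hub.} Take a new class $Z^*$. A \emph{final route} has length $\lambda^{27}$. It follows a route along $P_{m+1}$, except that its last vertex lies in $Z^*$, where $\sigma$ is the identity. For vertex sets $E,B$, let $R(E,B)\subseteq Z^*$ be the set of tips of the final routes $w_1,w_2,\dots$ from $E$ with no $w_i$ in $B$.

Choose $Q_0\subseteq Z^*$ by including each vertex independently with probability $1/L_{26}$. With probability $1-o(1)$, we have $|Q_0|\le2N/L_{26}$, each $B_{12}(v)$ contains at most $\lceil\log N\rceil$ vertices of $Q_0$, and
\begin{equation}\label{eq:hit}
R(E,B)\cap Q_0\ne\varnothing\quad\text{whenever $j\ge1$, $|E|,|B|\le j$ and $|R(E,B)|\ge jL_{27}$.}
\end{equation}
Indeed, the second property fails with probability at most $N(L_{25}/L_{26})^{\log N}$, and the third with probability at most $\sum_{j\ge1}(N+1)^{2j}\exp(-jL_{27}/L_{26})$. Fix such a set, and let $Q$ consist of $Q_0$ and the two ends of $P_{m+1}$. Let $K$ be given by Lemma~\ref{lem:hub}, using new classes.

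Form $F_0$ from $F$ by adding, as isolated vertices, all coloured vertices outside $K\cup P_1\cup\dots\cup P_{m+1}$.

\medskip\noindent\textbf{Step 2: making the ends sparse.} To \emph{switch} along a route $w_1,\dots,w_i$ from $x$ along $P_j$, delete the edges $\sigma(w_1)w_1,\dots,\sigma(w_i)w_i$ and add the edges
\[xw_1,\ \sigma(w_1)w_2,\ \dots,\ \sigma(w_{i-1})w_i.\]
For $i\ge1$ this raises the degree of $x$ by one, lowers the degree of the tip by one, and changes no other degree. For $i=0$ it does nothing.

For $j=1,\dots,m$ we construct a linear forest $F_j\supseteq F_{j-1}$ on $V(F_{j-1})\cup V(P_j)$. Choose one end of each path of $F_{j-1}$, uniformly and independently. Grow disjoint fans along $P_j$ at the chosen ends, starting from depth $0$. At the current depth, while two different fans have adjacent tips, record the two routes and the edge between their tips, and discard both fans. The remaining tips form a fragmented set, since a fan has at most $2^m=L_{56}$ tips. So by (G2) the remaining fans can be extended. At depth $m$, record one uniformly random route from each remaining fan, independently. Obtain $F_j$ from $F_{j-1}\cup P_j$ by switching along all recorded routes and adding all recorded edges.

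We check that $F_j$ is a linear forest. Direct each path of $F_{j-1}$ towards its chosen end. List these paths one after another, followed by $P_j$. Switching replaces an arc $\sigma(w)\to w$ by an arc into $w$ from the preceding tip. That tip comes earlier than $w$, because $P_j$ visits its classes in order. Hence all arcs point forwards, and all in-degrees and out-degrees are at most one. So the switches produce disjoint directed paths, and the tips of the recorded routes are last vertices of distinct paths. The recorded edges join some of these paths in pairs.

Every end of $F_m$ is an end of $F_0$ that was never chosen, an end of some $P_j$, or the tip of a random route. Put $u=\lceil\log N\rceil$. Any $u$ given ends of $F_0$ are never chosen with probability at most $2^{-mu}$, since different paths choose independently and each path has one end chosen. In a given round, any $u$ given vertices are all tips of random routes with probability at most $2^{-mu}$. Since
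\[(m+1)N\big(2L_{55}/L_{56}\big)^u<1,\]
there is an outcome in which every $B_{27}(v)$ contains at most $(m+1)u+2m\le L_{27}$ ends of $F_m$. Thus we may assume that the ends of $F_m$ form a $27$-sparse set.

\medskip\noindent\textbf{Step 3: closing the cycle.} We claim that there are disjoint final routes, one from each end of $F_m$, with tips in $Q_0$. Apply Menger's theorem to the layered digraph whose first layer has one node for each end and whose paths through all the layers are the final routes. If the claim fails, there are $j\ge1$ ends, occupying a vertex set $E$, and a set $B$ with $|B|<j$, such that $R(E,B)$ misses $Q_0$. By Lemma~\ref{lem:sparse} there are $2j$ disjoint fans of final routes from $E$. More than $j$ of them avoid $B$, so $|R(E,B)|\ge jL_{27}$. This contradicts \eqref{eq:hit}.

Switch along these routes in $F_m\cup P_{m+1}$, deleting no edge at their last vertices. List $V(F_m)$ first, then $P_{m+1}$ in order, then the vertices of $Q_0$ that were reached. Each vertex outside $F_m$ has at most one edge to an earlier vertex, so there is no cycle. The reached vertices of $Q_0$ and the ends of $P_{m+1}$ have degree one, and all other vertices have degree two. We therefore have disjoint paths which contain $F$, have their ends in $Q$, and are otherwise disjoint from $K$. They cover all coloured vertices outside $K$. Apply Lemma~\ref{lem:hub} to the pairs formed by their ends, and substitute the paths for the pairs.\qed

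\section{Joining the pieces}\label{sec:join}
The graph $G$ may have very small cuts between pieces, and coloured vertices could block them. So we reserve a connecting structure before choosing the pieces.

\subsection{A reservoir}
\begin{lemma}\label{lem:res}
Let $b$ be a large even integer and let $G$ be a non-complete $b^{10}$-tough graph. There are connected subgraphs $T_1,\dots,T_{b^2}$ and maps $\pi_i\colon V(G)\to V(T_i)$ with pairwise disjoint images such that
\begin{itemize}
\item[(R1)] $v\pi_i(v)$ is always an edge, and every fibre of $\pi_i$ has size at most $2b^5$;
\item[(R2)] $\sum_i d_{T_i}(v)\le20b$ for every vertex $v$;
\item[(R3)] $|\Gamma(X)|\ge b|X|/2$ for every subset $X$ of $R=\bigcup V(T_i)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $s=b^5$. By Theorem~\ref{thm:factor}, $G$ has an $s^2$-regular spanning subgraph $D$. Partition $V(G)$ at random into $V_1,\dots,V_s$. A given vertex fails to have between $s/2$ and $2s$ $D$-neighbours in every part with probability at most $2se^{-s/8}$. This event depends on at most $s^4$ others, so by the symmetric local lemma we can fix a partition with no failure.

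For $i\le b^2$, let each vertex spread one unit evenly over its $D$-neighbours in $V_i$. Each vertex of $V_i$ receives between $s/2$ and $2s$. By integrality of flows there is a map $\pi_i\colon V(G)\to V_i$ along edges of $D$, all of whose fibres have size between $s/2$ and $2s$. Call the vertices of $V_1,\dots,V_{b^2}$ \emph{centres}. Put $\rho=2b+4$ and give each centre $8\rho$ \emph{slots}.

An \emph{element of type $i$} consists of an edge $uv$ of $G$ with $\pi_i(u)\ne\pi_i(v)$, one slot at each of $\pi_i(u)$ and $\pi_i(v)$, and $2b$ further vertices, of which $b$ are $D$-neighbours of $u$ and $b$ are $D$-neighbours of $v$. Its $\rho$ resources are these two slots and $2b+2$ vertices. Regard it as an edge $\pi_i(u)\pi_i(v)$, and take the cycle matroid of the resulting multigraph. As $G$ is connected, a basis consists of a spanning tree on each $V_i$ with $i\le b^2$.

We verify the condition of Lemma~\ref{lem:basis}. Suppose that a set $F$ of elements has $p_i$ components on $V_i$. Taking the types in increasing order of $p_i$, greedily choose $\rho(p_i-1)$ elements of type $i$ between different components, keeping all resource sets disjoint. Suppose we get stuck at type $i$, and put $p=p_i\ge2$. The components pull back under $\pi_i$ to a partition of $V(G)$ into $p$ parts.

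Let $X_0$ consist of the vertices already used as resources, and the vertices at least half of whose $D$-neighbours are used. Then $|X_0|\le3b^2\rho^2(p-1)\le s(p-1)/8$. So at most $(p-1)/4$ fibres of $\pi_i$ lie inside $X_0$. At most $(p-1)/4$ centres in $V_i$ have no free slot; add their fibres to $X_0$ to obtain $X$. Then $|X|\le s(p-1)$, and at least $(p+1)/2$ parts have a vertex outside $X$. An edge of $G-X$ between different parts would give a further element. So $G-X$ has at least $(p+1)/2>1$ components, contradicting toughness.

Take a basis with disjoint resource sets, and let $T_i$ be the union of the walks $\pi_i(u)\,u\,v\,\pi_i(v)$ over its elements of type $i$. Then $T_i$ is connected and contains $V_i$. The total degree of a vertex is at most $8\rho+2\le20b$. The vertices $u,v$ of these elements have $b$ private neighbours each. Any set $X$ of centres has $|\Gamma(X)|\ge s^2|X|/(2sb^2)\ge b|X|$, by counting edges of $D$. At least half of any subset of $R$ is of one of these two kinds, which gives (R3).
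\end{proof}

\subsection{Covering the remaining vertices}
\begin{lemma}\label{lem:cover}
Let $G'$ have vertex partition $Y\cup U_1\cup\dots\cup U_q$, where $q\ge1$ and each $U_j$ is non-empty. Suppose that the following hold.
\begin{itemize}
\item[(i)] Each $y\in Y$ has six neighbours designated as its \emph{children}. No vertex has two parents, and no vertex is its own descendant.
\item[(ii)] Whenever $V(G')$ is partitioned into $p\ge2$ parts, so that no $U_j$ is split and each part contains some $U_j$, there is a matching of $8000(p-1)$ edges between different parts.
\end{itemize}
Then $G'$ has a linear forest $J$ without isolated vertices in which every vertex of $Y$ has degree two, and whose paths, viewed as edges between the sets $U_j$, form a connected multigraph with even degrees.
\end{lemma}
\begin{proof}
\textbf{Step 1: two connecting families.} We find families $\mathcal P_1,\mathcal P_2$ of non-trivial paths with ends in $\bigcup U_j$, all vertex-disjoint, such that each family forms a connected multigraph on $U_1,\dots,U_q$, and each $y\in Y$ has two children lying on none of the paths. If $q=1$, take empty families.

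Otherwise add a new vertex $z_j$ joined to all of $U_j$, and let $T=\{z_1,\dots,z_q\}$. For $y\in Y$, let $f(y)$ and $g(y)$ be two of its children. For $u\in U_j$ put $f(u)=z_j$. The \emph{tail} of $u\in V(G')$ is the following path to $T$. Go from $u$ to $f(u)$. If $f(u)\in Y$, go next to $g(f(u))$. After that, follow $f$ until reaching $T$.

Regard each edge $uv$ of $G'$ as an edge on $T$ joining the last vertices of the tails of $u$ and $v$. Take the union of $80$ copies of the cycle matroid of this multigraph. By the matroid union theorem (see~\cite{Sch}), its rank function is
\[r(F)=\min_{\mathcal Q}\big(e_{\mathcal Q}(F)+80(q-|\mathcal Q|)\big),\]
where $\mathcal Q$ ranges over partitions of $T$ and $e_{\mathcal Q}(F)$ counts the elements of $F$ between different parts. The resources of $uv$ are $u$, $v$ and their parents.

A partition $\mathcal Q$ with $p$ parts induces, through the tails, a partition as in (ii). In the resulting matching each resource belongs to at most seven edges, so each edge shares resources with at most $24$ others. Hence $320(p-1)$ of its edges have disjoint resource sets. It follows that the matroid has rank $80(q-1)$. If $\mathcal Q$ attains $r(F)$, then at least $320(p-1)-e_{\mathcal Q}(F)\ge4(80(q-1)-r(F))$ of these edges lie outside $F$. So Lemma~\ref{lem:basis} gives a basis $M$ with disjoint resource sets. Let $H$ be the union of the matching $M$ and the tails of its vertices.

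In $H$, a vertex $v\notin T$ can be adjacent only to its parent, to $f(v)$, to $g(v)$ and to its partner in $M$. A tail uses $vg(v)$ only if the parent of $v$ lies in $V(M)$. If also $v\in V(M)$, then the resources force this parent to be the partner of $v$. Hence $d_H(v)\le3$. The resources also ensure that at most two children of any $y$ lie in $V(M)$, so at most four lie in $H$.

An edge $vg(v)$ lies on at most one tail. An edge $vf(v)$ lies on at most three: the tails of $v$ and of its parent, and at most one tail that has already taken its $g$-step. The last is unique because it is recovered by following $f$ backwards from $v$ for as long as possible. Each edge of $M$ forms a walk with its two tails, and each edge of $H$ lies on at most four of these walks. As $M$ is a union of $80$ spanning trees on $T$, every edge cut of $H$ separating two vertices of $T$ has at least $20$ edges.

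Theorem~\ref{thm:WW} now gives two edge-disjoint $T$-connectors in $H$. Split their paths at $T$ and delete $T$. The resulting paths are vertex-disjoint, since degrees outside $T$ are at most three. They form the required families.

\medskip\noindent\textbf{Step 2: covering and parity.} Call a vertex \emph{free} if it lies on none of these paths. Start with all edges of $\mathcal P_1$, and every second edge of each path of $\mathcal P_2$. Process $Y$ with parents before children, joining each $y$ to enough free children to make its degree two. Let $J$ be the graph formed by these edges. It has maximum degree at most two. An added edge leads down through free vertices to a vertex of degree one, so it lies on no cycle. Thus $J$ is a linear forest. The paths of $\mathcal P_1$ are components of $J$, so the associated multigraph is connected.

All of this remains true if, on a path of $\mathcal P_2$, we exchange the chosen edges with the unchosen ones. This changes degrees only at the two ends of that path, each by one. The degree of $U_j$ in the multigraph has the parity of $\sum_{u\in U_j}d_J(u)$, and it is odd for an even number of indices $j$. Since $\mathcal P_2$ forms a connected multigraph, some subfamily of it has odd degree at exactly these indices. Make the exchange on that subfamily.
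\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $G$ is not complete. Write $\alpha=\alpha(G)$ and $\mu=\log\log(\alpha+16)\ge1$. Let $b$ be the least multiple of four which exceeds both $(2\mu)^4$ and a large absolute constant. For large $C$, the graph $G$ is $b^{108}$-tough.

Take $T_i$, $\pi_i$ and $R$ from Lemma~\ref{lem:res}. Let $W_1,\dots,W_q$ be a maximal family of disjoint pieces in $G-R$, and let $Y$ be the set of vertices of $G$ outside them.

A non-empty set $X$ which is not heavy has $|X|<\psi(|X|)\alpha$, and so $|X|\le(b^6\alpha)^2$. A piece has at most one vertex more than this. By the choice of $b$,
\[\log\log\big((b^6\alpha)^2+17\big)+1\le\mu+\log(24\log b)+1\le b^{1/4}.\]
Consequently every piece has $\lambda\le b^{1/4}$. Moreover $Y\setminus R$ has no heavy subset, so each $X\subseteq Y\setminus R$ has $\alpha(X)\ge|X|/b^{107}$. Toughness then gives $|\Gamma(X)|\ge b|X|$.

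\medskip\noindent\textbf{Step 1: colouring.} Together with (R3), this shows that $|\Gamma(X)|\ge b|X|/4$ for all $X\subseteq Y$. Give each $y\in Y$ a set of $b/4$ private neighbours as children. Each vertex has at most one parent, so the directed cycles of the parent relation are disjoint. Delete one arc from each. Every $y$ keeps at least $b/5$ children. Following children must eventually leave $Y$, so $q\ge1$.

Colour all the pieces at random as in Lemma~\ref{lem:colour}, each with its own parameters. For each $y\in Y$ with a child in a piece, add the event that fewer than six children of $y$ are uncoloured; vertices of $Y$ count as uncoloured. This event has probability at most $e^{-b/80}$ and weight at most $e^{-b/100}$. Each vertex $v$ of a piece is used by at most one such event, and $e^{-b/100}\le\eta_v/4$ because $\eta_v\ge2^{-b^{3/4}}$. By Lemma~\ref{lem:LLL}, we can make all the colourings good while leaving each $y$ six uncoloured children.

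\medskip\noindent\textbf{Step 2: connecting the pieces.} Let $G'$ be obtained from $G$ by deleting the coloured vertices, and let $U_j$ be the set of uncoloured vertices of $W_j$. Condition (i) of Lemma~\ref{lem:cover} holds. We check (ii).

By (G0), $|U_j|\ge b^6/4\ge2b^5+b^2$. For $i=1,\dots,b^2$ in turn, use (R1) and Hall's theorem to choose previously unchosen vertices $v_{ij}\in U_j$ such that $\pi_i(v_{i1}),\dots,\pi_i(v_{iq})$ are distinct. Adding the edges $v_{ij}\pi_i(v_{ij})$ to $T_i$ gives a connected subgraph of $G'$ meeting every $U_j$. For a partition as in (ii), each of these $b^2$ subgraphs has at least $p-1$ edges between different parts. Their union, as a multigraph, has maximum degree at most $20b+1$. So these edges contain a matching of size at least $b^2(p-1)/(42b)\ge8000(p-1)$. Let $J$ be given by Lemma~\ref{lem:cover}.

\medskip\noindent\textbf{Step 3: the Hamilton cycle.} Add a \emph{temporary} edge between every two vertices in the same piece. Follow an Euler tour of the multigraph formed by the paths of $J$, joining consecutive paths by temporary edges. On one visit to each piece, also pass through all its vertices outside $J$. (If $J$ is empty, then $G$ is a single piece, and we take any spanning cycle of temporary edges.) This gives a Hamilton cycle consisting of $J$ and temporary edges.

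We remove the temporary edges one piece at a time. Deleting those inside $W_j$ leaves isolated vertices of $W_j$, including all its coloured vertices, and non-trivial paths with both ends in $U_j$. Let $F$ consist of the uncoloured isolated vertices, and one edge joining the ends of each non-trivial path. Apply Theorem~\ref{thm:piece} to $W_j$ and $F$, and substitute the paths back for the edges of $F$. We obtain a Hamilton cycle in which the temporary edges inside $W_j$ have been replaced by edges of $W_j$, and nothing else has changed. After treating every piece, we have a Hamilton cycle of $G$.\qed

\section{Concluding remarks}\label{sec:conc}
Conjecture~\ref{conj} remains open. The double logarithm in Theorem~\ref{thm:main} has a specific source. A piece of order $N$ is only a sublinear expander, and our hub accepts ends at density $\exp(-(\log\log N)^{O(1)})$. Each round in the proof of Theorem~\ref{thm:piece} halves the density of the original ends, and each round consumes new colour classes. To reach constant toughness along these lines, one would at least need to reuse classes between rounds, or to let their sizes decrease with the density of the ends.

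\end{document}
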